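# A central limit theorem for toral eigenfunctions at every energy, and Bourgain's question on nodal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sequence of normalised Laplace eigenfunctions on $\mathbb T^2$ has asymptotically Gaussian values if and only if its largest Fourier coefficient tends to zero. No assumption is made on the eigenvalues. It follows that equidistribution of the wave directions alone implies Berry's random wave model and the Nazarov–Sodin asymptotic for the number of nodal domains. This answers a question of Bourgain.

## 1. Introduction

An *eigenfunction* will mean a function on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ of the form
$$f(x)=\sum_{\xi\in\mathcal E}a_\xi e(\xi\cdot x),\qquad \mathcal E=\{\xi\in\mathbb Z^2:|\xi|^2=E\},\qquad a_{-\xi}=\overline{a_\xi},\qquad \sum|a_\xi|^2=1,$$
where $E\ge1$ and $e(t)=e^{2\pi it}$. Write $N=|\mathcal E|$, let $\mathcal N_f$ be the number of nodal domains of $f$, and put $\rho_f=\sum|a_\xi|^2\delta_{\xi/\sqrt E}$.

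For a symmetric measure $\rho$ on the unit circle, let $h_\rho$ be the stationary Gaussian field on $\mathbb R^2$ with spectral measure $\rho$. If $\rho$ is a probability measure, the expected number of nodal domains of $h_\rho$ inside a square of side $R$ is $c_{NS}(\rho)R^2+O(R)$. The constant $c_{NS}(\rho)$ is weakly continuous in $\rho$ [NS, KW].

### Previous results

Bourgain [B] proved $\mathcal N_f/E\to c_{NS}(\text{uniform})$, assuming that $\rho_f$ equidistributes, in two settings: coefficients of equal modulus along a density one set of energies, and arbitrary coefficients when $E$ has boundedly many prime factors. In the introduction to [B] he raised the possibility that equidistribution alone suffices.

Buckley and Wigman [BW] proved $\mathcal N_f/E=c_{NS}(\rho_f)+o(1)$ under two hypotheses. The coefficients are *flat*, meaning $|a_\xi|^2\le N^{-1+o(1)}$, and $\mathcal E$ has few additive relations of each fixed length. The second hypothesis holds for a density one set of energies [BB]. Later work on local weak limits [I], small scales and nodal length [S] also treats flat coefficients and a density one set of energies.

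These proofs use the method of moments, which is not available at every energy. After advances in [CDW, LY], Xie and Zhang [XZ] proved uniform $L^p$ bounds for $p<6$ and the bound $O(N^3)$ for six-term relations. The corresponding bound for relations of length eight or more is open.

### New results

Let $f_n$ be **any** sequence of eigenfunctions, with energies $E_n$ and coefficients $a_{n,\xi}$. Let $x$ be uniform on $\mathbb T^2$.

**Theorem 1.** The following are equivalent.

(a) $f_n(x)$ converges in law to a standard Gaussian.

(b) $\int f_n^4\to3$.

(c) $\max_\xi|a_{n,\xi}|\to0$.

This is a deterministic analogue of the fourth moment theorem [NP].

**Theorem 2.** Regard $\Phi_n(y)=f_n(x+y/\sqrt{E_n})$ as a random element of $C^\infty(\mathbb R^2)$.

(a) If $\max|a_{n,\xi}|\to0$ and $\rho_{f_n}\to\rho$, then $\Phi_n\to h_\rho$ in law.

(b) In general, a subsequence of $\Phi_n$ converges in law to
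$$h_\sigma(y)+\operatorname{Re}\sum_jc_jz_j\,e(\zeta_j\cdot y).$$
Here $(c_j)\in\ell^2$, the $\zeta_j$ are unit vectors, and $(z_j)$ is Haar distributed on a closed subgroup of $(S^1)^{\mathbb N}$, independently of $h_\sigma$.

**Theorem 3.**

(a) For every $\varepsilon>0$ there is $\delta>0$ such that every eigenfunction with $\max|a_\xi|\le\delta$ satisfies $|\mathcal N_f/E-c_{NS}(\rho_f)|\le\varepsilon$.

(b) If $\rho_{f_n}\to\rho$ and $\rho$ has no atoms, then $\mathcal N_{f_n}/E_n\to c_{NS}(\rho)$.

(c) If $\rho_{f_n}\to\rho$ and $\rho$ is not purely atomic, then $\liminf\mathcal N_{f_n}/E_n>0$.

Part (b) answers Bourgain's question. Part (a) removes the arithmetic hypothesis of [BW] and replaces flatness by the condition that is necessary for Gaussian behaviour. Our proof gives no rate of convergence and no new $L^p$ bounds.

### Method

We pass to a limit in distribution before taking moments, so we never count additive relations. Divisibility by a Gaussian prime power splits $\mathcal E$ into two parts that can be translated separately. In Sections 3–5 we use this to show that the limit has all moments, and that the first non-Gaussian cumulant could only be the eighth.

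That exception corresponds to the degree eight invariant of the real Clifford group [NRS]. It forces $f$ to correlate with quadratic phases over $\mathbb F_2$. In Sections 6–7 we show that the best such correlation would be almost independent of $x$, which the eigenvalue equation forbids.

Several ideas are borrowed. Splitting by Gaussian primes appears in [BB, XZ], and the size argument in Lemma 13 is in the spirit of [CC]. We also use weak limits of characters [HMP], integrability from conditional moments [Br], box seminorms as in [HK], and the link between the $U^3$ norm and stabilizer states [ABD]. The one deep input to Theorem 1 is the following.

**Inverse theorem** [GGMT, Corollary 1.6]. There is an absolute constant $C_0$ such that, if $\phi:\mathbb F_2^r\to[-1,1]$ has $\|\phi\|_{U^3}\ge\delta$, then $|\mathbb E\,\phi\,(-1)^Q|\gg\delta^{C_0}$ for some polynomial $Q$ of degree at most two.

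## 2. Walls and limit fields

### Walls

Identify $\mathbb Z^2$ with $\mathbb Z[i]$. For each prime $p\equiv1\pmod4$ dividing $E$, write $p=\pi\bar\pi$ and $p^{e_p}\|E$. There is $g\in\mathbb Z[i]$ such that the elements of $\mathcal E$ are
$$\text{unit}\cdot g\prod_p\pi^{j_p}\bar\pi^{\,e_p-j_p},\qquad 0\le j_p\le e_p.$$

A *wall* $A$ is a pair of *moduli* $\{\pi^j,\bar\pi^{\,e_p+1-j}\}$ with $1\le j\le e_p$. Its weight is $w(A)=\log p$. Each $\xi\in\mathcal E$ is divisible by exactly one of the two moduli, so $A$ splits $\mathcal E$ into two *sides*. Both sides are symmetric under $\xi\mapsto-\xi$. A list of $s$ walls splits $\mathcal E$ into *cells* labelled by $\mathbb F_2^s$.

Let $\operatorname{dist}(\xi,\xi')$ be the total weight of the walls separating $\xi$ from $\xi'$. Then $\xi'=\text{unit}\cdot\xi\alpha/\bar\alpha$ for some $\alpha\in\mathbb Z[i]$ with $\log|\alpha|^2=\operatorname{dist}(\xi,\xi')$. Hence
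$$\#\{\xi':\operatorname{dist}(\xi,\xi')\le L\}\le Ce^L.\tag{1}$$

### Limit fields

We use ultraproducts along a non-principal ultrafilter $\mathcal U$, Loeb measure, and Keisler's Fubini theorem; see [LW]. An *internal* object is one given by a sequence of ordinary objects. Every Loeb measurable set is internal up to a null set.

Take eigenfunctions with $\max|a_{n,\xi}|\to0$. They define an internal eigenfunction $f$. Let $\mu$ be the Loeb measure on $\mathcal E$ given by the weights $|a_\xi|^2$, and let $\Omega$ be the Loeb space of the torus. Subsets of $\mathcal E$, other than residue classes, are always taken symmetric.

For a bounded internal function $v$ on $\mathcal E$, let $X(v)$ be the standard part of
$$f^v(x)=\sum a_\xi v(\xi)e(\xi\cdot x).$$
A nonzero vector has at most two ordered representations as $\xi+\xi'$. This observation of Zygmund gives $\|f^v\|_4^4\le3\|v\|^4$, where $\|v\|$ is the $L^2(\mu)$ norm. So $X$ extends to a linear isometry $L^2(\mu)\to L^2(\Omega)$ with the same $L^4$ bound. The same observation shows that
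$$v\otimes v'\mapsto X(v)X(v')-\mathbb EX(v)X(v')\quad\text{is bounded from }L^2(\mu)\otimes L^2(\mu)\text{ to }L^2(\Omega).\tag{2}$$

We call $X$ a *limit field* and $v$ a *multiplier*. We have $\overline{X(v)}=X(v^*)$, where $v^*(\xi)=\overline{v(-\xi)}$. Call $v$ *real* if $v=v^*$. Say that $X$ is *Gaussian on $B$* if $X(v)$ is Gaussian for every real $v$ supported in $B$. Sections 3–7 prove:

> **Every limit field is Gaussian.**

### Diffuse sets

Let $\Gamma$ be the group of multipliers $\gamma_y(\xi)=e(\xi\cdot y)$ with $y\in\Omega$. We call them *translations*. For $\gamma\in\Gamma$, the process $v\mapsto X(\gamma v)$ has the same law as $X$.

The weak closure $\overline\Gamma$ of $\Gamma$ in $L^2(\mu)$ is closed under products and conjugation. Since $\Gamma$ is bounded, each element of $\overline\Gamma$ is a weak limit of a sequence in $\Gamma$.

Suppose $\gamma_j\to\chi$ weakly and $v$ is real. Then $u_j=(\gamma_j-\chi)v$ tends weakly to zero. By (2),
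$$X(u_j)\to0,\qquad X(u_j)^2\to\lim\|u_j\|^2=\|v\|^2-\|\chi v\|^2\qquad\text{weakly in }L^2(\Omega).\tag{3}$$

Call a set $D$ *diffuse* if $1_{D^c}\in\overline\Gamma$. Countable unions of diffuse sets are diffuse. If $\gamma_j\to1_{D^c}$ weakly, then $\gamma_j\to1$ strongly on $D^c$. So (3) and invariance give, for real $v$,
$$\mathbb E\big[X(v1_D)^2\,\big|\,X(v1_{D^c})\big]=\|v1_D\|^2.\tag{4}$$

A *random translation* is $\gamma_y$, where $y$ has an internal law $\nu$. It is *mixing on $B$* if
$$\sum_{\xi,\xi'\in B}|\hat\nu(\xi-\xi')|^2|a_\xi|^2|a_{\xi'}|^2$$
is infinitesimal. This sum equals $\mathbb E|\langle\gamma1_B,\gamma'\rangle|^2$ for two independent samples. By Cauchy–Schwarz, mixing implies that $\int\gamma v\,d\mu=0$ almost surely, for each $v$ supported in $B$.

For a modulus $q$, let $H_q\subset\Omega$ be the annihilator of the ideal $(q)$. Let $D_q$ be the side $\{q\nmid\xi\}$ with all residue classes mod $q$ of positive measure removed.

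**Lemma 4.** (a) $D_q$ is diffuse.

(b) If $D$ is diffuse, some random translation is mixing on $D$ and almost surely equals $1$ a.e. on $D^c$.

*Proof.* (a) The uniform element of $H_q$ is mixing on $D_q$ and equals $1$ on $\{q\mid\xi\}$. Fix $\varepsilon>0$ and finitely many of the removed classes. By the pigeonhole principle, with positive probability this element is within $\varepsilon$ of $1$ on all of them. There are only countably many removed classes, so every weak neighbourhood of $1_{D_q^c}$ meets $\Gamma$.

(b) Choose $\gamma_j$ with $\|(\gamma_j-1)1_{D^c}\|<2^{-j}$ and $|\langle\gamma_i1_D,\gamma_j\rangle|<2^{-j}$ for $i<j$. By overspill, this sequence extends to an internal sequence of infinite hyperfinite length satisfying the same inequalities. Take a uniformly random term. ∎

We call $D_q,D_{q'}$ the *diffuse parts* of the wall $\{q,q'\}$. The wall is *active on $B$* if both meet $B$ in positive measure.

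## 3. A non-Gaussian field has many active walls

**Proposition 5.** Suppose $X$ is not Gaussian on an internal set $B_0$. Then there is an internal $B\subset B_0$ of positive measure with the following property. For every infinite $L>0$, apart from an internal set of *exceptional* walls of total weight at most $L$, every wall that separates two points of $B$ is active on $B_0$.

*Proof.* **Step 1.** We claim that for some real $v\ne0$ supported in $B_0$ and some $\varepsilon>0$, the set $\{\gamma v:\gamma\in\Gamma,\ \|\gamma v-v\|\le\varepsilon\}$ is precompact.

Suppose not. Fix a real $v_0$ supported in $B_0$, and put $\Psi(v)=e^{\|v\|^2/2}\,\mathbb Ee^{iX(v)}$. Let $v$ be real with $\|v\|\le\|v_0\|$, let $\gamma_j\to\chi$ weakly, and put $\sigma^2=\|v\|^2-\|\chi v\|^2$. Invariance gives
$$\mathbb Ee^{iX(v)}=\mathbb Ee^{iX(\chi v)}e^{iX(u_j)}.$$
Expand the last factor to second order. By (3) and the $L^4$ bound,
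$$|\Psi(v)-\Psi(\chi v)|\le C\sigma^3,$$
where $C$ depends only on $\|v_0\|$.

If $v\neq0$ is supported in $B_0$, our supposition provides $\chi$ with $0<\sigma\le\varepsilon$. Apply the estimate with $\chi$ and then with $\bar\chi$. For $v'=|\chi|^2v\neq v$ this gives
$$|\Psi(v)-\Psi(v')|\le C\varepsilon(\|v\|^2-\|v'\|^2).$$

Now consider the multipliers $\phi v_0$, with $\phi$ even and $0\le\phi\le1$, that satisfy
$$|\Psi(v_0)-\Psi(\phi v_0)|\le C\varepsilon(\|v_0\|^2-\|\phi v_0\|^2).$$
This family is closed under decreasing limits of $\phi$, so it has a minimal element. By the previous paragraph that element is $0$. Letting $\varepsilon\to0$ gives $\Psi(v_0)=1$. So $X$ is Gaussian on $B_0$, a contradiction.

**Step 2.** Let $B_1\subset B_0$ be an internal version of $\{v\ne0\}$, and let $G$ be the closure of $\Gamma$ in $L^2(B_1)$. Its topology is convergence in measure, so by Step 1 it is a locally compact abelian group. By the structure theorem [HR, 24.30], $G$ has an open subgroup $\mathbb R^a\times G_0$ with $G_0$ compact.

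For small $\varepsilon$, any subgroup within distance $3\varepsilon$ of $G_0$ therefore lies in $G_0$. Fix finitely many translations that are within $\varepsilon$ of $G_0$ and whose $\varepsilon$-balls cover it. An internal subgroup of $\Omega$ has image in $G_0$ if and only if each of its elements is within $2\varepsilon$ of one of these translations. This is an internal condition, and it is preserved by sums of two subgroups. So among the internal subgroups of the $E$-torsion of $\Omega$ with image in $G_0$ there is a largest one, $K$.

The image of $K$ is precompact, so $\mathbb E_{y\in K}|\int_{B_1}\gamma_y\,d\mu|^2>0$. By orthogonality, some coset $Z$ of $K^\perp$ meets $B_1$ in positive measure. Put $B=B_1\cap(Z\cup-Z)$.

Choose an infinite integer $J$ with $2\log J!\le L$. Suppose a wall separates two points of $B$ and has a modulus $q=\pi^j$ with $D_q\cap B_0$ null. Then $B_1$ is a.e. covered by countably many classes mod $q$, so $H_q$ has precompact image in $G$. A finite index subgroup of that image lies in $G_0$, whence $J!\,H_q\subset K$.

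Some point of $B$ is divisible by $q$. It follows that $q\mid J!\,\xi$ for all $\xi\in B$. Some other point of $B$ is not divisible by $q$, so
$$\min_B\operatorname{ord}_\pi<j\le\min_B\operatorname{ord}_\pi+\operatorname{ord}_p(J!).$$
The walls having a modulus in this range have total weight at most $2\log J!$. ∎

Put $L_*=\log(1/\max|a_\xi|^2)$, which is infinite. By (1), a set of diameter at most $L_*/2$ is null.

**Corollary 6.** $X$ is Gaussian on $B_0$ in each of the following cases.

(a) No wall is active on $B_0$.

(b) $B_0$ is internal and is covered by an internal family of sides, each meeting $B_0$ in a null set.

*Proof.* Otherwise take $B$ from Proposition 5. In case (a), $B$ has diameter at most $L_*/2$, which is impossible. In case (b), every side of the family that meets $B$ belongs to an exceptional wall, so there are at most $L$ such sides. Their largest mass in $B_0$ is infinitesimal. Choose the infinite number $L$ so that its product with this mass is infinitesimal. Then $B$ is null, a contradiction. ∎

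## 4. Limit fields have all moments

**Proposition 7.** For each $\ell<\infty$ there is an absolute constant $C_\ell$ such that $\|X(v)\|_\ell\le C_\ell\|v\|$ in every limit field.

*Proof.* Let $T(\lambda)$ be the supremum of $\mathbb P(|X(v)|>\lambda)$ over real unit $v$. Fix such a $v$, and measure mass by $|v|^2\mu$.

If there is a diffuse set of mass in $[1/3,2/3]$, call it $D$. Otherwise the diffuse sets of mass below $1/3$ are closed under finite unions. Let $D$ be their essential union, which is diffuse and has mass at most $1/3$. In this second case $D$ contains the smaller diffuse part of every wall. So $X(v1_{D^c})$ is Gaussian by Corollary 6(a).

Put $U=X(v1_{D^c})$ and $V=X(v1_D)$. By (4), the probability that $|U|$ and $|V|$ both exceed $0.1\lambda$ is at most $100\lambda^{-2}T(0.1\lambda)$. Thus
$$\mathbb P(|X(v)|>\lambda)\le\mathbb P(|U|>0.9\lambda)+\mathbb P(|V|>0.9\lambda)+100\lambda^{-2}T(0.1\lambda).\tag{5}$$

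Suppose $T(\lambda)\ll_\ell\lambda^{-\ell}$ for some $\ell\ge4$, as holds for $\ell=4$. Put $\omega(\lambda)=\lambda^\ell\min(\lambda,H)^2$ and $K=\sup\omega T<\infty$, and multiply (5) by $\omega(\lambda)$.

The last term becomes $O_\ell(1)$, and so does a Gaussian tail. Since $\omega(c\lambda)\ge c^4\omega(\lambda)$ for $c\ge1$, a piece of mass $\theta\le2/3$ contributes at most $(\theta/0.81)^2K$. In both cases
$$K\le\tfrac59(0.81)^{-2}K+O_\ell(1)\le0.85K+O_\ell(1).$$
Letting $H\to\infty$ gives $T(\lambda)\ll_\ell\lambda^{-\ell-2}$, and the result follows by induction. ∎

## 5. Only the eighth cumulant can survive

Suppose some limit field is not Gaussian. Let $m\ge3$ be the least order of a nonzero joint cumulant in any limit field. Write $\kappa(v_1,\dots,v_m)$ for the joint cumulant of $X(v_1),\dots,X(v_m)$.

All $\xi/g$ are congruent to $1$ mod $1+i$, so $-1\in\Gamma$. Hence $m=2k$ is even.

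A polynomial in $X$ of degree below $m$ has the same expectation as for the Gaussian process with the same covariance. For a monomial of degree $m$, the two expectations differ by $\kappa$. Wick products are always formed using this covariance.

**Lemma 8.** Let $D$ be diffuse. Suppose $a$ of the multipliers $v_i$ are supported in $D$ and the others in $D^c$. If $0<a<\max(k,3)$, then $\kappa(v_1,\dots,v_m)=0$.

*Proof.* Let $Y$ and $Y'$ be the Wick products of the two groups, so that $\kappa=\mathbb EYY'$. Write $Y^\gamma$ for the result of multiplying every multiplier in $Y$ by $\gamma$. Take $\gamma_j\to1_{D^c}$ weakly. Then $Y'^{\gamma_j}\to Y'$ in $L^2$.

The Wick product of degree $a$ is a bounded map on $L^2(\mu)^{\otimes a}$. This follows from the Gaussian formula if $2a<m$, and from (2) if $a=2$. So $Y^{\gamma_j}\to0$ weakly, and $\kappa=\mathbb EY^{\gamma_j}Y'^{\gamma_j}\to0$. ∎

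### Box forms

Let $m=2^dt$. Take $d$ random translations, all mixing on a set that supports the multipliers in use. Let $\gamma_{j,0},\gamma_{j,1}$ be independent samples of the $j$th, and put $\gamma_\epsilon=\prod_j\gamma_{j,\epsilon_j}$ for $\epsilon\in\{0,1\}^d$. For Wick products $Y_\epsilon$ of degree $t$, define the *box form of depth $d$* by
$$\langle Y_\epsilon\rangle=\mathbb E_\gamma\,\mathbb E\prod_\epsilon Y_\epsilon^{\gamma_\epsilon}.$$
By mixing, variables at different vertices are almost surely uncorrelated. So the box form is the average of $\kappa$ over the translated multipliers, and Lemma 8 applies to it.

Define $\|Y\|_\square^{2^d}$ as the absolute value of the form whose entries are $Y$ at even vertices and $\bar Y$ at odd ones. The usual Cauchy–Schwarz arguments for box norms show that $\|\cdot\|_\square$ is a seminorm and that $|\langle Y_\epsilon\rangle|\le\prod\|Y_\epsilon\|_\square$. We also use two reflection properties.

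**(R1)** A nonzero box form stays nonzero if the entries on one facet are replaced by the conjugates of the entries on the opposite facet. This is a single Cauchy–Schwarz step.

**(R2)** Let $D$ be diffuse. Suppose $Y_\epsilon=Y'_\epsilon Y''_\epsilon$, where the two factors have degree $t/2$ and are supported in $D$ and $D^c$ respectively. If $\langle Y_\epsilon\rangle\ne0$, then a box form of depth $d+1$ with entries $Y'_\epsilon,\overline{Y'_\epsilon}$ is nonzero.

To prove (R2), apply the random translation of Lemma 4(b) to all the multipliers. It fixes every $Y''_\epsilon$. Average over it, and remove $\prod (Y''_\epsilon)^{\gamma_\epsilon}$ by Cauchy–Schwarz.

### An extremal field

Box forms of depth $0$ are the cumulants themselves. Let $d$ be the largest depth of a nonzero box form in any limit field. Put
$$\mathsf N(v)=\|:\!X(v)^t\!:\|_\square^{2^d}.$$
Let $\Lambda$ be the supremum of $\mathsf N(v)$ over all limit fields, all choices of mixing translations, and all complex unit multipliers $v$. By polarisation and Proposition 7, $0<\Lambda<\infty$.

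The supremum is attained, by a diagonal argument. Take examples with bounded internal $v$ whose values tend to $\Lambda$, and put $\phi=f^v$. The value $\mathsf N(v)$ depends only on the limiting joint law of the $2^d$ random translates of $\phi$. From the $j$th example choose an index $n$ at which this law is within $1/j$ of its limit. We may also require that $\max|\hat\phi|\le1/j$, and that the mixing sums for the weights
$$a_\xi^2=\tfrac12\big(|\hat\phi(\xi)|^2+|\hat\phi(-\xi)|^2\big)$$
are at most $1/j$. These coefficients define a new limit field, with multiplier $v=\hat\phi/a$. The uniform bounds of Proposition 7 give $\mathsf N(v)=\Lambda$.

We work in this field from now on. In it, $\|v1_B\|^2=\mu(B)$ for all symmetric $B$. Call $B$ *extremal* if $\mu(B)>0$ and $\mathsf N(v1_B)=\Lambda\mu(B)^k$.

**Lemma 9.** (a) If a real function on $\{0,1\}^d$ has average in $\{0,\pm1\}$ on every face, of every dimension, then it is zero or $\pm$ a character.

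(b) Suppose that each coordinate of a random element of $\mathbb F_2^s$ is constant or unbiased, conditionally on any values of any other coordinates. Then the element is uniform on an affine subspace.

*Proof.* (a) Vertices and edges show that the function is either identically zero or $\pm1$-valued. In the second case its product over each two-dimensional face is $1$, so it is $\pm$ a character.

(b) Take a maximal jointly uniform set of coordinates. Apply (a) to the conditional mean of any other coordinate, written as $\pm1$. Maximality excludes the zero function. ∎

**Proposition 10.** Suppose a wall is active on an extremal set $B$. Then $m=8$ and $d=3$. Moreover, each diffuse part meets $B$ in an extremal set of measure $\mu(B)/2$.

*Proof.* Split $B$ into the two diffuse parts $D_0,D_1$ and the remainder $Z$. Let their relative measures be $\theta_0\ge\theta>0$ and $\beta$, so that $\beta\le1-2\theta$. Expand the form defining $\mathsf N(v1_B)$ over these three sets, and divide by $\Lambda\mu(B)^k$. The terms fall into three groups.

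*Terms without $D_1$.* Their sum has modulus at most $(1-\theta)^k$.

*Terms with both $D_0$ and $D_1$.* By Lemma 8 these vanish if $m=4$. Otherwise a nonzero term has exactly $k$ multipliers in each of $D_0,D_1$. Give a multiplier the sign $+1$ or $-1$ according to which set supports it, and average the signs at each vertex.

By (R1) and Lemma 8, the resulting function satisfies the hypothesis of Lemma 9(a). It is not zero, by (R2) and the maximality of $d$. So it is $\pm$ a nonconstant character. There are therefore at most $c=2^{d+1}-2$ nonzero terms, each of modulus at most $(\theta\theta_0)^{k/2}$.

*Terms with $D_1$ but without $D_0$.* Let $P(z)$ be the normalised form with every multiplier multiplied by $1_Z+z1_{D_1}$. The sum in question is $P(1)-P(0)$. We have $|P(z)|\le(\beta+\theta|z|^2)^k$. By Lemma 8, the polynomial $P-P(0)$ vanishes to order $k'=\max(k,3)$ at zero. The maximum principle gives, for every $b\ge1$,
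$$|P(1)-P(0)|\le b^{-k'}\big((\beta+\theta b^2)^k+\beta^k\big).\tag{6}$$

The three bounds must add up to at least $1$.

If $k=2$, take $b^2=1/\theta$. Then (6) is at most $5\theta^{3/2}(1-\theta)^2<1.5\theta$, while $(1-\theta)^2\le1-1.5\theta$. This is a contradiction.

If $k\ge3$, take $b^2=\max(1,\beta/\theta)$. We obtain $1\le\Theta(\beta)$, where
$$\Theta(\beta)=(1-\theta)^k+G(\beta)+(\beta\theta)^{k/2}+c\big(\theta(1-\theta-\beta)\big)^{k/2}.$$
Here $G(\beta)=(\beta+\theta)^k$ for $\beta\le\theta$, and $G(\beta)=(4\beta\theta)^{k/2}$ for $\beta\ge\theta$. The function $G$ is $C^1$ and convex. So $\Theta$ is convex, and it suffices to examine the two endpoints. Note that $c\le2$ if $k=3$. If $k\geq 4$ then $c\le4k-2$, so $c\,2^{4-k}\le14$.

*The endpoint $\beta=0$.* If $k=3$, then $\Theta\le(\theta^{3/2}+(1-\theta)^{3/2})^2<1$. If $k\ge4$, put $s=\theta(1-\theta)\le1/4$. Then
$$\Theta\le\theta^4+(1-\theta)^4+14s^2=1-4s+16s^2\le1.$$
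Equality requires $k=4$, $c=14$ and $\theta=1/2$.

*The endpoint $\beta=1-2\theta$, with $\theta<1/2$.* There are four cases.

- If $k=3$ and $\theta\ge1/3$, then $\Theta\le2(1-\theta)^3+2\theta^3+1/27<1$.
- If $k=3$ and $\theta\le1/3$, then $\Theta<1$ follows from $9\sqrt{\theta(1-2\theta)^3}<3-3\theta-\theta^2$. For $\theta\le1/4$ the left side is at most $2.07$ and the right side is at least $2.18$. For $\theta\ge1/4$ the corresponding bounds are $1.6$ and $1.88$.
- If $k\ge4$ and $\theta\ge1/3$, then $\Theta\le2(1-\theta)^4+\theta^2(1-2\theta)^2+14\theta^4$. This is convex in $\theta$, and equals $47/81$ at $1/3$ and $1$ at $1/2$. So $\Theta<1$.
- If $k\ge4$ and $\theta\le1/3$, then
$$\Theta\le(1-\theta)^4+17\theta^2(1-2\theta)^2+14\theta^4\le1-\tfrac{65-34-14}{27}\,\theta<1.$$

Hence $\beta=0$, $\theta=1/2$, $k=4$ and $d=3$, and all the bounds are equalities. Equality for the first group says that $D_0$ is extremal. By symmetry, so is $D_1$. ∎

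The extremal field is not Gaussian, so by Corollary 6(a) it has a wall that is active on $\mathcal E$. Therefore **$m=8$, $d=3$ and $t=1$.**

## 6. Stabilizer states

This section concerns ordinary finite objects. A (real) *stabilizer state* on $\mathbb F_2^s$ is a unit vector $\psi=|V|^{-1/2}1_V(-1)^Q$, where $V$ is an affine subspace and $\deg Q\le2$. For $F:\mathbb F_2^s\to\mathbb R$, put
$$\|F\|_{\rm st}=\max_\psi\langle F,\psi\rangle\le\|F\|_{\ell^2}.$$

Fixing a variable in a stabilizer state gives a scalar multiple of a stabilizer state. So does summing over a variable, say $\epsilon_1$. This is clear if the projection is injective on $V$. Otherwise write $Q=\epsilon_1\ell+Q'$, and note that $\sum_{\epsilon_1}(-1)^Q=2\cdot1_{\ell=0}(-1)^{Q'}$.

**Lemma 11.** If $F=(F_0,F_1)$ is split according to the first variable, then
$$\|F\|_{\rm st}^2\le\|F_0\|_{\rm st}^2+\|F_1\|_{\rm st}^2,\qquad \|F\|_{\rm st}^2\le\tfrac12\|F_0+F_1\|_{\rm st}^2+\tfrac12\|F_0-F_1\|_{\rm st}^2.$$

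*Proof.* We have $\langle F,\psi\rangle=\sum_i\langle F_i,\psi_i\rangle=\frac12\sum_\pm\langle F_0\pm F_1,\psi_0\pm\psi_1\rangle$. The vectors $\psi_i$ and $\psi_0\pm\psi_1$ are multiples of stabilizer states. Apply Cauchy–Schwarz. ∎

Let $f$ be an eigenfunction and $S$ a list of $s$ walls. Let $F_S(f)(x)$ be the vector, indexed by $\mathbb F_2^s$, of the partial Fourier sums of $f$ over the cells. Put
$$M_S(f)=\|F_S(f)\|_{\rm st}^2,$$
a function on $\mathbb T^2$. Applying the $L^4$ bound to each cell, and to its derivatives, gives
$$\int M_S(f)\le1,\qquad\int M_S(f)^2\le3,\qquad\int|\nabla M_S(f)|^2\le CE.\tag{7}$$

The next lemma uses the discreteness of the set of stabilizer states; compare the list bounds in [CGYZ].

**Lemma 12.** For each $c>0$ there is $\delta(c)>0$ such that $\int M_S(f)\ge c$ implies $\operatorname{Var}M_S(f)\ge\delta(c)$, for all $f$ and $S$.

*Proof.* Otherwise take counterexamples $F_n$ with variance tending to $0$ and mean tending to $\tau^2$, where $\tau>0$. By averaging over base points, choose $x_n$ so that
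$$G_n(y)=F_n\big(x_n+y/(2\pi\sqrt{E_n})\big)$$
is bounded in $L^2(\{|y|<2\};\ell^2)$ and $\|G_n\|_{\rm st}\to\tau$ in measure on that disc. We have $\Delta G_n=-G_n$. By interior estimates, the functions $\langle G_n,\psi\rangle$ have uniformly bounded derivatives on the unit disc. Hence $\|G_n\|_{\rm st}\to\tau$ uniformly there.

For a sequence $\psi=(\psi_n)$ of stabilizer states, put $u_\psi=\lim_{\mathcal U}\langle G_n,\psi_n\rangle$. It solves $\Delta u=-u$. We claim that only countably many functions $u_\psi$ occur.

Every stabilizer state $\psi$ belongs to an orthonormal basis $\mathcal B(\psi)$ of stabilizer states with the following property: the nonzero coefficients of any stabilizer state in this basis have equal modulus. Indeed, choose affine coordinates $(\epsilon',\epsilon'')$ in which $V=\{\epsilon''=0\}$, and take the vectors
$$|V|^{-1/2}(-1)^{Q(\epsilon)+z'\cdot\epsilon'}1_{\epsilon''=z''}.$$
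The coefficients of a stabilizer state, as a function of $(z',z'')$, arise by summing over the variables $\epsilon'$. So they again form a stabilizer state.

Call two sequences orthogonal if their inner products tend to zero along $\mathcal U$. By Bessel's inequality, a pairwise orthogonal family of sequences with $u_\psi\ne0$ is countable. Take a maximal such family. Any $\psi'$ with $u_{\psi'}\ne0$ fails to be orthogonal to some member $\psi$ of it. By the equal modulus property,
$$\psi'_n=J^{-1/2}\sum_{j\le J}\pm b_{j,n}$$
for $\mathcal U$-most $n$, with $J$ fixed and $b_{j,n}\in\mathcal B(\psi_n)$. Two sequences from $\mathcal B(\psi_n)$ are either orthogonal or equal along $\mathcal U$, so they give only countably many functions $u_b$. This proves the claim.

At each point of the unit disc, the sequence of maximisers gives $u_\psi=\tau$. So one function $u_\psi$ equals $\tau$ on a set of positive measure. Being analytic, it is constant. This contradicts $\Delta u=-u$. ∎

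For a wall $A$, let $\theta_{A,0},\theta_{A,1}$ be the masses of its sides under the weights $|a_\xi|^2$. Let $f_{A,i}$ be the normalised restriction of $f$ to side $i$. Define
$$\mathcal D_A(f,S)=\sum_{i}\theta_{A,i}\|M_S(f)-M_S(f_{A,i})\|_2^2,\qquad \mathsf H(f)=\sum_Aw(A)\min_i\theta_{A,i},$$
omitting sides of mass zero in the first sum. By (7), $\mathcal D_A\le6$. The quantity $\mathsf H(f)$ is at least half the mean distance between two independent frequencies. So (1) gives
$$\mathsf H(f)\ge\tfrac14\log(1/\max|a_\xi|^2)-C.\tag{8}$$

**Lemma 13 (Poincaré inequality).** With an absolute constant $C$,
$$\sum_Aw(A)\mathcal D_A(f,S)\ge\mathsf H(f)\operatorname{Var}M_S(f)-C.$$

*Proof.* Write $M=M_S(f)$. If the frequencies of an eigenfunction lie in a sublattice, then so do those of $M_S$ applied to it, by periodicity. In particular, $\hat M$ is supported in $(g)$. Also, writing $\theta_q$ for the mass of $\{q\mid\xi\}$,
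$$\mathcal D_A\ge\sum_{\eta\ne0}|\hat M(\eta)|^2\sum_{q\in A,\ q\nmid\eta}\theta_q.$$

Let $n_A\in\{0,1,2\}$ be the number of moduli of $A$ that divide $\eta$. In each of the three cases, the inner sum is at least $\min_i\theta_{A,i}+(1-n_A)/2$. For $0\ne\eta\in(g)$, unique factorisation gives
$$\sum_Aw(A)n_A\le\log(|\eta|^2/|g|^2),\qquad\text{while}\qquad\sum_Aw(A)=\log(E/|g|^2).$$
So the left side of the lemma is at least
$$\sum_{\eta\ne0}|\hat M(\eta)|^2\Big(\mathsf H(f)-\tfrac12\log(|\eta|^2/E)\Big).$$
Now use $\log s\le s$ and the gradient bound in (7). ∎

## 7. The eighth cumulant vanishes

We return to the extremal field of Section 5. From now on "active" means active on $\mathcal E$. The lemmas of Section 6 transfer to internal objects.

### Step 1. Structure of the active walls

**(i)** *The form $\kappa$ does not vanish identically on any set $B$ of positive measure.* Since $t=1$, $\mathsf N^{1/8}$ is a seminorm. If $\kappa$ vanished on $B$, we would get $\Lambda=\mathsf N(v1_{B^c})\le\Lambda(1-\mu(B))^4$.

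**(ii)** *For finitely many active walls, the label of a $\mu$-random point is uniform on an affine subspace.* By Proposition 10, the sides of an active wall are diffuse. By the same proposition and induction, each cell of positive measure is extremal, and a further active wall either bisects it or is a.e. constant on it. Apply Lemma 9(b).

Call $r$ active walls *independent* if all $2^r$ cells have measure $2^{-r}$. By (ii), this is equivalent to the internal condition that all cells have mass above $2^{-r-1}$. The *rank* of an internal list is the supremum of the sizes of its finite independent sublists.

**(iii)** *If an internal list of active walls has finite rank $r$, then outside an internal null set all its labels are affine functions of $r$ independent ones.* By (ii), each wall agrees a.e. with such a function. In each of the $2^r$ cells, the sides that are null in that cell form an internal family. Their union in the cell is null by Corollary 6(b) and (i).

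Apply Proposition 5 with $B_0=\mathcal E$ and $L=\sqrt{L_*}$, obtaining a set $B$. Let $\mathcal W$ be the internal set of non-exceptional walls that separate two points of $B$, and let $W$ be its total weight. All these walls are active.

The rank of $\mathcal W$ is infinite. Otherwise, by (iii), some subset of $B$ of positive measure would have diameter at most $L$.

By (i) and polarisation, there is a real internal unit multiplier $u$, vanishing outside $B$ and bounded by a finite $K$, with $\kappa(u,\dots,u)\ne0$. Put $f_0=f^u$. Constants may now depend on $u$.

### Step 2. Correlation with a stabilizer state

*There is $c>0$ such that $\int M_S(f_0)\ge c$ for every internal list $S$ of active walls whose rank is finite and sufficiently large.*

By (iii), it suffices to treat $r$ independent walls. Indeed, deleting a null set changes $F_S(f_0)$ infinitesimally in $L^2$, and an injective affine map sends stabilizer states to stabilizer states.

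Let $X_\epsilon$ be $X$ applied to the restriction of $u$ to the cell $\epsilon\in\mathbb F_2^r$. Expand $\kappa(u,\dots,u)$ over $8$-tuples of cells. By Proposition 7, each term is $O(2^{-4r})$.

In a nonzero term, each wall splits the eight labels evenly or not at all, by Lemma 8. By (R2) at depth $0$, the four labels on one side, each taken twice, are again the labels of a nonzero cumulant. Iterate this and apply Lemma 9(b). It follows that the eight labels are uniformly distributed on an affine subspace.

Subspaces of dimension at most two account for $O(2^{3r})$ tuples. Each three-dimensional subspace accounts for $8!$ tuples, and has $8\cdot|GL_3(\mathbb F_2)|=1344$ parametrisations as a cube. For eight distinct cells, the cumulant equals the moment. Hence, with $\phi(\epsilon)=2^{r/2}X_\epsilon$,
$$\kappa(u,\dots,u)=30\,\mathbb E\|\phi\|_{U^3}^8+O(2^{-r}).$$

All moments of $\phi(\epsilon)$ are bounded uniformly in $r$, and $\|\phi\|_{U^3}\le\|\phi\|_{L^8}$. Put $\ell=8(C_0+1)$. For large $r$, with probability bounded below, we therefore have both $\|\phi\|_{U^3}\gg1$ and $\|\phi\|_{L^\ell}\ll1$.

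On this event, truncating $\phi$ at a large height $H$ changes it by $O(H^{-C_0})$ in $L^8$. By the inverse theorem, the truncation has correlation $\gg H^{1-C_0}$ with a quadratic phase. For a large fixed $H$, this gives $\|(X_\epsilon)\|_{\rm st}\gg1$, which proves the claim.

### Step 3. A random process

Fix a large finite $R$. Sample walls $A_1,A_2,\dots$ independently from $\mathcal W$, with probabilities $w(A)/W$. Let $T$ be the largest hyperinteger for which $A_1,\dots,A_T$ has rank at least $R$ with probability below $1/2$.

Adding one wall raises the rank by at most one. So the rank of this list is at least $R-1$ with probability at least $1/2$. If it is at least $2R$, then the walls that come after the rank first reaches $R$ have rank at least $R$ themselves. This has probability at most $1/4$. Thus
$$\mathbb P\big(R-1\le\operatorname{rank}(A_1,\dots,A_T)<2R\big)\ge\tfrac14.\tag{9}$$

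For $1\le j\le T$, obtain $f_j$ from $f_{j-1}$ by one of three moves.

- With probability $1/4$, do nothing.
- With probability $1/4$, change the sign of the coefficients on one side of $A_j$.
- With probability $1/2$, *restrict*: choose a side of $A_j$ with probability equal to its mass under $f_{j-1}$, restrict to that side, and normalise.

Put $S_j=(A_{j+1},\dots,A_T)$ and $M_j=M_{S_j}(f_j)$. Conditionally on the walls, Lemma 11 says that $M_j(x)$ is a nonnegative submartingale for every $x$. By (7), its expected conditional variances, integrated in $x$, sum to at most $3$.

Comparing the first move with the third shows that the integrated conditional variance at step $j$ is at least $\frac18\mathcal D_{A_j}(f_{j-1},S_j)$. The wall $A_j$ is independent of $(f_{j-1},S_j)$. Therefore
$$\sum_j\mathbb E\,\Delta_j\le24,\qquad\text{where }\ \Delta_j=\frac1W\sum_{A\in\mathcal W}w(A)\mathcal D_A(f_{j-1},S_j).\tag{10}$$

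Call step $j$ a *success* if all of the following hold:

- it restricts to a side of mass at most $1/2$;
- all squared coefficients of $f_{j-1}$ have modulus at most $e^{-L_*/2}$;
- $\int M_j\ge c/2$.

### Step 4. There are few successes

Condition on $(f_{j-1},S_j)$, assume that the second condition holds, and put $M=M_{S_j}(f_{j-1})$.

Suppose $\int M<c/4$. Then a success requires $\|M-M_j\|_2\ge c/4$, so its probability is at most $8c^{-2}\Delta_j$.

Suppose $\int M\ge c/4$. By the first condition, the probability of success is at most $\mathsf H(f_{j-1})/W$. Walls that do not separate two points of $B$ have $\mathcal D_A=0$, and the exceptional walls contribute at most $6L$ to the sum in Lemma 13. So Lemmas 12 and 13 give
$$W\Delta_j\ge\delta(c/4)\,\mathsf H(f_{j-1})-C-6L\ge\tfrac12\delta(c/4)\,\mathsf H(f_{j-1}).$$
The last inequality holds because $\mathsf H(f_{j-1})\ge L_*/8-C$ by (8), whereas $L=\sqrt{L_*}$.

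In both cases the probability of success is $O_c(\Delta_j)$. By (10), the expected number of successes is bounded independently of $R$.

### Step 5. There are many successes

Condition on a list of walls as in (9). By Step 2, the submartingale $\int M_j\in[0,1]$ starts at or above $c$. By optional stopping, it stays at or above $c/2$ throughout with probability at least $c/2$.

Let $r$ be the rank of the walls used at restricting steps. Each wall is so used with probability $1/2$. Hence $r\ge R/4$ with probability tending to $1$ as $R\to\infty$.

Condition on the types of the moves. The chosen sides are then distributed as the sides containing a $|u|^2\mu$-random point. By (iii), almost surely they are all determined by the choices at the $r$ restricting steps that increase the rank. Each of the $2^r$ resulting paths has probability at most $K^22^{-r}$. Almost surely the final cell has non-infinitesimal mass, so the second condition for success holds at every step.

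At any step, at most one side has mass above $1/2$. So for a fixed $J$, at most $(2r+1)^J$ paths choose a side of mass at most $1/2$ fewer than $J$ times. Their total probability is at most $K^2(2r+1)^J2^{-r}$, which tends to zero as $r\to\infty$.

For large $R$, the expected number of successes is therefore at least $\frac14\cdot\frac c4\cdot J$. Since $J$ is arbitrary, this contradicts Step 4. **Hence every limit field is Gaussian.** ∎

## 8. Proofs of the theorems

**Theorem 1.** The ultrafilter was arbitrary, so we have proved that (c) implies (a). Four points of $\mathcal E$ with sum zero cancel in pairs, which gives
$$\int f^4=3-3\sum|a_\xi|^4.$$
Hence (b) and (c) are equivalent. This identity and Fatou's lemma show that (a) implies (b). ∎

**Theorem 2.** All derivatives of $\Phi_n$ have bounded second moments, so Sobolev embedding gives tightness. A real combination $\sum t_j\Phi_n(y_j)$ equals $f_n^v(x)$ for the bounded real multiplier $v(\xi)=\sum t_je(\xi\cdot y_j/\sqrt{E_n})$. Under the hypotheses of (a), it is asymptotically Gaussian with the required variance. This proves (a).

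For (b), list the pairs $\pm\xi_{n,j}$ by decreasing coefficient size, padding with zero coefficients. Pass to a subsequence along which $2a_{n,\xi_{n,j}}\to c_j$, the directions of $\xi_{n,j}$ tend to $\zeta_j$, and the law of $(e(\xi_{n,j}\cdot x))_j$ converges. The limiting law has all Fourier coefficients in $\{0,1\}$, so it is Haar measure on a closed subgroup.

Remove the first $J_n$ pairs from $f_n$, where $J_n\to\infty$ sufficiently slowly. The removed part gives the series in the statement. The remainder has coefficients tending to zero. By (a), along a further subsequence it gives a Gaussian field $h_\sigma$, possibly zero.

It remains to prove independence. Let $X$ be the limit field of the normalised remainder, let $v$ be real, and let $\eta$ be any internal frequency. The uniform random translation is mixing on $\mathcal E$. So there are translations $\gamma_1,\gamma_2,\dots$ for which the $\gamma_jv$ are pairwise orthogonal. Since $X$ is Gaussian, the variables
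$$Z_j=e^{iX(\gamma_jv)}-\mathbb Ee^{iX(v)}$$
are independent. By translation invariance, $|\mathbb E\,Z_je(\eta\cdot x)|$ does not depend on $j$. By Bessel's inequality it is zero. Taking for $\eta$ all integer combinations of the $\xi_{n,j}$ proves independence. ∎

**Theorem 3.** Let $\mathcal N(\Phi,R)$ be the number of nodal domains of $\Phi$ inside the centred open square of side $R$. By [BW, Lemma 3.1], which holds for every eigenfunction,
$$\mathcal N_{f_n}/E_n=R^{-2}\,\mathbb E\,\mathcal N(\Phi_n,R)+O(1/R)\qquad(1<R^2<E_n).$$

For (a), compactness and the continuity of $c_{NS}$ reduce the claim to sequences with $\max|a_{n,\xi}|\to0$ and $\rho_{f_n}\to\rho$. Then $E_n\to\infty$ and $\Phi_n\to h_\rho$.

Almost surely $h_\rho$ has no singular zero. This follows from Bulinskaya's lemma unless $\rho$ is supported on one antipodal pair, in which case $h_\rho$ is a nonzero plane wave. Nonsingular nodal curves are stable under $C^1$ perturbations, and $\mathcal N(\Phi_n,R)=O(R^2)$ by the Faber–Krahn inequality. So every limit point of $\mathbb E\,\mathcal N(\Phi_n,R)$ lies between $\mathbb E\,\mathcal N(h_\rho,R-1)$ and $\mathbb E\,\mathcal N(h_\rho,R+1)$. Letting $R\to\infty$ proves (a).

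If $\rho$ has no atoms, then $\max|a_{n,\xi}|\to0$. So (b) follows from (a).

For (c), take any subsequential limit as in Theorem 2(b). The measure $\rho-\sigma$ is purely atomic, so $\sigma$ has infinite support. If a compactly supported distribution annihilates $h_\sigma$ almost surely, its Fourier transform vanishes on that support. By analyticity it then vanishes on the whole circle. Thus the support of the law of $h_\sigma$ contains the closed span of all real plane waves of unit frequency.

The other summand lies in this span and is independent of $h_\sigma$. So the Bessel function $J_0(2\pi|y|)$ lies in the support of the limit. Every function close to it has a nodal domain inside the unit disc. Hence, for a proportion of points $x$ bounded below, the disc of radius $E_n^{-1/2}$ about $x$ contains a nodal domain of $f_n$. Each nodal domain is counted for a set of $x$ of area at most $\pi/E_n$. So $\mathcal N_{f_n}\gg E_n$ along the subsequence. Every subsequence has such a further subsequence, which proves (c). ∎
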